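\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{enumitem}
\usepackage{tikz-cd}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{unnumberedtheorem}{Theorem}
\newtheorem*{unnumberedcorollary}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notn}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cX}{\mathcal X}
\newcommand{\set}{\mathcal S\mathit{et}}
\newcommand{\sset}{\mathit s\set}
\newcommand{\uu}{\mathsf u}
\newcommand{\ff}{\mathsf f}
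\newcommand{\vv}{\mathsf t}
\DeclareMathOperator{\Psh}{Psh}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\sk}{sk}

\title[Cones and triangulations of cubical sets]{Cones and triangulations of\\ cubical sets with connections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the model structure underlying the Dedekind cubical model of type theory is Quillen equivalent, via triangulation, to the Kan--Quillen model structure. The result holds for a larger class of sites, and one of them provides De Morgan cubical type theory with a model whose homotopy theory is that of spaces.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Homotopy type theory is meant to be a language for spaces, and cubical type theories are versions of it in which the univalence axiom computes. Each of them is organized around a formal interval, which may carry further operations: the two \emph{connections} $\wedge$ and $\vee$, and the \emph{reversal} $\neg$. The De Morgan cubical type theory of Cohen--Coquand--Huber--M\"ortberg \cite{CCHM} has all three. Such theories are interpreted in categories of cubical sets, where the types are the fibrations of a Quillen model structure \cite{SattlerEEP}.

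To read a theorem of the type theory as a theorem about spaces, one wants this model structure to present the homotopy theory of spaces. This often fails. As observed by Buchholtz and Sattler \cite{SattlerTalk}, the quotient of the interval by the reversal is not contractible in De Morgan cubical sets, and neither is the quotient of the square by its diagonal reflection in cartesian cubical sets.

Positive results are known for intervals with less structure. Awodey--Cavallo--Coquand--Riehl--Sattler \cite{ACCRS} obtain spaces from cartesian cubical sets by imposing an equivariance condition on fibrations. Cavallo--Sattler \cite{CSElegance} prove that cartesian cubical sets with \emph{one} connection present spaces, and in \cite{CSReversals} they use a twisted interval to interpret a theory with a reversal in a model that presents spaces.

The case of \emph{two} connections is that of \emph{Dedekind cubical sets}, the presheaves on the posets $[1]^n$ and all monotone maps between them. Their relation to simplicial sets was studied in \cite{KV,SattlerIdempotent,SW,HR}, and it is known that they present spaces once more weak equivalences are added. Whether any need to be added is left open in \cite{SW,CSElegance,ACCRS}, and it is shown in \cite{CSElegance} that the Reedy-theoretic method used for one connection is not available for two. We know of no earlier answer.

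In this paper we prove that none need to be added. The argument applies to any \emph{conical site}, by which we mean a full subcategory of finite posets that contains the chains, consists of posets with a least element, and is closed under principal up-sets. It also allows coefficients in a topos. In the statement, both categories carry the model structure whose cofibrations are the monomorphisms and whose weak equivalences are generated by the interval.

\begin{unnumberedtheorem}[Theorem~\ref{maintheorem}]
For every conical site $\cA$ and every Grothendieck topos $\cE$, the triangulation functor
\[T\colon\Psh(\cA;\cE)\to\Psh(\Delta;\cE)\]
creates weak equivalences, and is both a left and a right Quillen equivalence.
\end{unnumberedtheorem}

The first instance of the theorem answers the question above.

\begin{unnumberedcorollary}[Corollary~\ref{dedekind}]
The type-theoretic model structure on Dedekind cubical sets coincides with the test model structure, and is Quillen equivalent to the Kan--Quillen model structure.
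\end{unnumberedcorollary}

A second instance concerns the full theory of \cite{CCHM}. We replace $[1]$ by the poset of Kleene's three truth values, in which ``unknown'' lies below ``false'' and ``true''. This is an interval with both connections and a reversal, and its least element is a midpoint onto which it contracts symmetrically. We call the presheaves on its powers \emph{ternary cubical sets}.

\begin{unnumberedcorollary}[Corollary~\ref{demorgan}]
Ternary cubical sets carry a model of De Morgan cubical type theory whose homotopy theory is that of spaces.
\end{unnumberedcorollary}

The use of cones is suggested by the work of Gagna--Ozornova--Rovelli \cite{GOR} on nerves of cones of strict $\omega$-categories, which builds on Steiner's \cite{Steiner}. There, a simplex that avoids the cone point lies in the base, and every other simplex is connected to a conical one by canonical witnesses. The faces of a witness are either witnesses again or occur earlier in a filtration that involves a rank, so that simplices can be attached in pairs. Our argument resembles this scheme, although it uses none of the theorems of \cite{GOR}. Here the witness for a cell of a poset with least element $\bot$ is its cone to $\bot$, as in the following picture for an edge.
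\[
g=\fbox{\begin{tikzcd}[ampersand replacement=\&] x\ar[r]\& y\end{tikzcd}}
\qquad\qquad
\text{cone on }g=\fbox{\begin{tikzcd}[ampersand replacement=\&] x\ar[r]\& y\\ \bot\ar[u]\ar[r,equal]\&\bot\ar[u]\end{tikzcd}}
\]
A cell that preserves least elements commutes with cones, and every other cell has smaller rank.

The pairing of \cite{GOR} is defined on non-degenerate simplices, and cubical sets have no comparable normal form. Our argument differs in two ways. First, we attach all cells of top rank at once, by means of an object in which only the relations among these cells are imposed; the cones remain well defined there. Second, we run the induction over all subobjects of presheaves of a given rank, and not only over those presheaves themselves.

We work in classical set theory, and we make no claim about a constructive version of the results.

\section{Conical sites and their homotopy theories}

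This section fixes the sites and the model structures, and establishes that triangulation is part of two Quillen pairs.

\subsection{Conical sites}

We write $[k]$ for the chain $\{0<\dots<k\}$. The \emph{height} of a non-empty finite poset is the largest $k$ such that it contains a copy of $[k]$.

\begin{defn}
A \emph{conical site} is a small full subcategory $\cA$ of the category of finite posets and monotone maps such that:
\begin{enumerate}[leftmargin=*,label={\normalfont(C\arabic*)}]
\item $\cA$ contains $[k]$ for all $k\ge0$;
\item every object of $\cA$ has a least element $\bot$;
\item for every $P$ in $\cA$ and $p\in P$, the poset $P_{\ge p}$ is isomorphic to an object of $\cA$.
\end{enumerate}
\end{defn}

The category $\Delta$ is a conical site. The following two examples are the ones we care about.

\begin{ex}\label{exdedekind}
Let $\square$ be the full subcategory on the cubes $[1]^n$, and let $\cD$ be obtained by adding the chains. A principal up-set of a cube is a face, so $\cD$ is a conical site. The chain $[k]$ is a retract of $[1]^k$: send $j$ to the sequence of $j$ ones followed by zeros, and send a sequence to the length of its initial run of ones. Hence presheaves on $\cD$ are the same as presheaves on $\square$, that is, Dedekind cubical sets.
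\end{ex}

\begin{ex}\label{externary}
Let $V=\{\uu,\ff,\vv\}$ be the poset with $\uu<\ff$ and $\uu<\vv$. Let $\square_V$ be the full subcategory on the powers $V^n$, and let $\cK$ be obtained by adding the chains. A principal up-set of $V^n$ is isomorphic to a power of $V$, so $\cK$ is a conical site. The map
\[\kappa\colon V\to[1],\qquad\kappa(\uu)=\kappa(\ff)=0,\quad\kappa(\vv)=1,\]
has a section, so $[k]$ is a retract of $V^k$. Hence presheaves on $\cK$ are the same as presheaves on $\square_V$, that is, ternary cubical sets.
\end{ex}

From now on $\cA$ is a conical site and $\cE$ is a Grothendieck topos.

\begin{notn}
We denote
\begin{itemize}[leftmargin=*]
\item by $\Psh(\cA;\cE)$ the topos of functors $\cA^{\mathrm{op}}\to\cE$, omitting $\cE$ when $\cE=\set$;
\item by $NP$, for a poset $P$, the presheaf on $\cA$ of monotone maps into $P$, and by $I$ the presheaf $N[1]$, with its two endpoints $0$ and $1$;
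\item by $X\times A$, for $X$ in $\Psh(\cA;\cE)$ and $A$ in $\Psh(\cA)$, the object $M\mapsto\coprod_{A(M)}X(M)$;
\item by $\mathbf a\colon\Psh(\cB)\to\cE$ the sheafification functor of a chosen small site $\cB$ for $\cE$. It preserves colimits and finite limits, and has a fully faithful right adjoint.
\end{itemize}
An object of $\Psh(\cA;\cE)$ is \emph{discrete} if it is isomorphic to a constant functor. We identify an object $E$ of $\cE$ with the corresponding constant functor.
\end{notn}

A \emph{homotopy} is a map $X\times I\to Y$. A map is a \emph{homotopy equivalence} if it is invertible up to zigzags of homotopies.

\begin{defn}\label{defcone}
Let $P$ be a poset with a least element, and let $g\colon M\to P$ and $\tau\colon M\to[1]$ be monotone maps. The \emph{cone} of $g$ along $\tau$ is the monotone map
\[
c_\tau g\colon M\to P,\qquad (c_\tau g)(m)=
\begin{cases}g(m)&\text{if }\tau(m)=1,\\ \bot&\text{if }\tau(m)=0.\end{cases}
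\]
\end{defn}

\begin{rmk}\label{contractible}
For $h\colon M'\to M$ we have $(c_\tau g)h=c_{\tau h}(gh)$. So the cones define a homotopy $NP\times I\to NP$ from the constant map at $\bot$ to the identity. In particular, the projection $X\times NP\to X$ is a homotopy equivalence for every $X$.
\end{rmk}

\subsection{Interval model structures}

An \emph{interval} in a Grothendieck topos $\cX$ is an object $H$ with two disjoint global points $0$ and $1$. A \emph{naive fibration} is a map with the right lifting property against the inclusions
\begin{equation}\label{openbox}
(A\times H)\cup(B\times\{\epsilon\})\hookrightarrow B\times H
\end{equation}
for all monomorphisms $A\hookrightarrow B$ and $\epsilon\in\{0,1\}$.

\begin{thm}[{\cite[\S2]{CisinskiTopos}; see also \cite[\S1.3]{Cisinski}}]\label{cisinski}
For every interval $H$ in $\cX$ there is a cofibrantly generated model structure on $\cX$ with the following properties.
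\begin{enumerate}[leftmargin=*]
\item The cofibrations are the monomorphisms.
\item An object is fibrant if and only if its map to the terminal object is a naive fibration, and a map between fibrant objects is a fibration if and only if it is a naive fibration.
\item The projections $X\times H\to X$ are weak equivalences.
\end{enumerate}
\end{thm}

We call this the \emph{$H$-model structure}. By (3), homotopy equivalences with respect to $H$ are weak equivalences. Unless stated otherwise, $\Psh(\cA;\cE)$ carries the $I$-model structure.

\begin{ex}
On $\Psh(\Delta)=\sset$ this is the Kan--Quillen model structure. On Dedekind cubical sets it has the same cofibrations and fibrant objects as the type-theoretic model structure of \cite{SattlerEEP}, and is therefore equal to it; see \cite{SW}.
\end{ex}

\begin{rmk}\label{gluing}
All objects are cofibrant, which has two standard consequences. A left Quillen functor out of $\cX$ preserves all weak equivalences. Moreover, pushouts along monomorphisms and colimits of sequences of monomorphisms are homotopy colimits, so that a levelwise weak equivalence between two such diagrams induces a weak equivalence on colimits.
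\end{rmk}

\begin{lem}\label{criterion}
Let $F$ be a left adjoint from the $H$-model structure on $\cX$ to a model category. If $F$ preserves cofibrations and sends every projection $X\times H\to X$ to a weak equivalence, then $F$ is left Quillen.
\end{lem}

\begin{proof}
The functor $F$ sends the maps $X\times\{\epsilon\}\to X\times H$ to acyclic cofibrations. By stability under pushouts and two-out-of-three, it does the same to the maps \eqref{openbox}. Its right adjoint thus sends fibrations to naive fibrations, and so it preserves fibrations between fibrant objects. Together with the preservation of cofibrations by $F$, this implies that the adjunction is a Quillen pair \cite[Proposition~7.15]{JT}.
\end{proof}

\subsection{Triangulation}

Restriction along the full inclusion $\Delta\subseteq\cA$ defines the \emph{triangulation} functor
\[T\colon\Psh(\cA;\cE)\to\Psh(\Delta;\cE).\]
It has a left adjoint $L$ and a right adjoint, given by Kan extension, and the unit $K\to TLK$ is invertible. For $E$ in $\cE$ and a simplicial set $K$ we have
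\[L(E\times K)\cong E\times LK\quad\text{and}\quad L\Delta[k]\cong N[k].\]
On Dedekind cubical sets $T$ is the usual triangulation, since it preserves colimits and sends the $n$-cube to $\Delta[1]^n$.

The next result is known for Dedekind cubical sets \cite{SattlerIdempotent,SW}. We include a proof in the generality that we need.

\begin{prop}\label{quillenpairs}
The functors $T$ and $L$ are left Quillen.
\end{prop}

The proof relies on two lemmas about $L$.

\begin{lem}\label{Lmono}
The functor $L$ preserves monomorphisms.
\end{lem}

\begin{proof}
Assume first that $\cE=\set$. It suffices to treat $\partial\Delta[k]\hookrightarrow\Delta[k]$, and the case $k=0$ is clear. For $k\ge1$, the presheaf $L\partial\Delta[k]$ is the coequalizer of
\[\coprod_{i<j}N([k]\setminus\{i,j\})\rightrightarrows\coprod_iN([k]\setminus\{i\}).\]
The summands on the right are subobjects of $N[k]$, and those on the left are their pairwise intersections. So the coequalizer is their union in $N[k]$.

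For $\cE=\Psh(\cB)$ the functor $L$ is computed objectwise in $\cB$. In general, every monomorphism of $\Psh(\Delta;\cE)$ is the sheafification of a monomorphism of simplicial presheaves, and $\mathbf a$ commutes with $L$ and preserves monomorphisms.
\end{proof}

\begin{lem}\label{Lhorn}
For every $E$ in $\cE$, the functor $F\colon\sset\to\Psh(\cA;\cE)$ given by $FK=E\times LK$ is left Quillen.
\end{lem}

\begin{proof}
The functor $F$ preserves colimits, and it preserves monomorphisms by Lemma~\ref{Lmono}. By Remark~\ref{contractible}, each map $F\Delta[k]\to E$ is a weak equivalence.

For a non-empty proper subset $S\subset[k]$, let $\Lambda_S\subset\Delta[k]$ be the union of the faces indexed by $S$. We show that $F\Lambda_S\to E$ is a weak equivalence by induction on $|S|$. If $|S|=1$, then $\Lambda_S$ is a simplex. Otherwise write $S=S'\sqcup\{j\}$. Then $\Lambda_S$ is the union of $\Lambda_{S'}$ and of a copy of $\Delta[k-1]$, which meet in the union of $|S'|$ of the $k$ faces of $\Delta[k-1]$. Since $1\le|S'|\le k-1$, we conclude by induction and Remark~\ref{gluing}. It follows that $F$ sends horn inclusions to acyclic cofibrations.
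\end{proof}

\begin{proof}[Proof of Proposition~\ref{quillenpairs}]
The functor $T$ preserves monomorphisms, and $T(X\times I)=TX\times\Delta[1]$. So it is left Quillen by Lemma~\ref{criterion}.

For $L$, by Lemmas~\ref{criterion} and~\ref{Lmono} it suffices to show that $L(K\times\Delta[1])\to LK$ is a weak equivalence for every $K$ in $\Psh(\Delta;\cE)$. Source and target preserve colimits and monomorphisms as functors of $K$. Hence the class of objects $K$ with this property is closed under pushouts along monomorphisms and under colimits of sequences of monomorphisms. By Lemma~\ref{Lhorn}, it contains the product of any object of $\cE$ with any simplicial set.

An arbitrary $K$ is the union of its skeleta. If $D_n\subseteq K_n$ is the subobject of degenerate simplices, then $\sk_nK$ is obtained from $\sk_{n-1}K$ by a pushout of the monomorphism
\[(K_n\times\partial\Delta[n])\amalg_{D_n\times\partial\Delta[n]}(D_n\times\Delta[n])\hookrightarrow K_n\times\Delta[n].\]
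Indeed, this holds for simplicial sets, hence for simplicial presheaves, and it is preserved by $\mathbf a$. The source and the target of this monomorphism belong to the class. By induction so do all skeleta of $K$, and hence so does $K$.
\end{proof}

\section{Features of the cells of a presheaf}\label{cells}

In this section and the next one we assume that $\cE=\Psh(\cB)$, and \emph{presheaf} means presheaf of sets on $\cA\times\cB$. A \emph{cell} of a presheaf $X$ over $(M,b)$ is an element $x\in X(M,b)$. Its restriction along $(h,v)\colon(M',b')\to(M,b)$ is denoted by $x\cdot(h,v)$. A reader interested only in the two corollaries from the introduction may take $\cB$ to be the terminal category and ignore $b$ and $v$.

\subsection{The rank of a presheaf}

\begin{defn}
Let $k\ge-1$. A \emph{presentation of rank at most $k$} of a presheaf $X$ is an epimorphism
\begin{equation}\label{presentation}
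\pi\colon Y=\coprod_\alpha NP_\alpha\times\cB(-,b_\alpha)\to X
\end{equation}
in which each $P_\alpha$ is an object of $\cA$ of height at most $k$. We say that $X$ has \emph{rank at most $k$} if it admits such a presentation. A presheaf is \emph{$k$-bounded} if it is isomorphic to a subpresheaf of a presheaf of rank at most $k$.
\end{defn}

Having rank at most $k$ passes to quotients, and being $k$-bounded passes to subpresheaves. Only the empty presheaf is $(-1)$-bounded.

\begin{rmk}\label{exhaustion}
Let $X^{\le k}\subseteq X$ be generated by the cells over pairs $(M,b)$ with $M$ of height at most $k$. Then $X^{\le k}$ has rank at most $k$, and $X$ is the union of the increasing sequence $(X^{\le k})_{k\ge0}$.
\end{rmk}

The following example shows that $X^{\le k}$ need not arise from $X^{\le k-1}$ by attaching representables along subobjects, as it would for simplicial sets.

\begin{ex}
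Let $\cA=\cD$. Consider the maps $g,g'\colon[1]^2\to[2]$ that send $00$, $01$, $11$ to $0$, $1$, $2$, with $g(10)=0$ and $g'(10)=2$. Let $X$ be the coequalizer of $Ng$ and $Ng'$, and let $x$ be the image of $\id_{[2]}$. The maps $g$ and $g'$ have the same unique section, so $\id_{[2]}$ is identified with no other cell, and $x$ does not lie in $X^{\le1}$. Nevertheless its two degeneracies $x\cdot g$ and $x\cdot g'$ are equal.
\end{ex}

\begin{lem}\label{discrete}
Subpresheaves and quotients of discrete presheaves are discrete.
\end{lem}

\begin{proof}
The map $X([0],b)\to X(M,b)$ has a retraction, given by restriction to $\bot$. So $X$ is discrete if and only if every cell $x$ satisfies $x=x\cdot(e,\id)$, where $e\colon M\to M$ is constant at $\bot$. This condition passes to subpresheaves and to quotients.
\end{proof}

\subsection{Conical cells}

We fix a presentation \eqref{presentation} of rank at most $k$, with $k\ge0$. A cell of $Y$ over $(M,b)$ is a triple $y=(\alpha,g,u)$ with $g\colon M\to P_\alpha$ and $u\colon b\to b_\alpha$. For $\tau\colon M\to[1]$ we set
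\[c_\tau y=(\alpha,c_\tau g,u).\]
By Remark~\ref{contractible} this defines a homotopy $c\colon Y\times I\to Y$ with $c_1=\id$. Its other end $c_0$ is idempotent, and its image is the discrete presheaf $\coprod_\alpha\{\bot\}\times\cB(-,b_\alpha)$.

\begin{defn}
A cell $y=(\alpha,g,u)$ of $Y$ is \emph{conical} if $g(\bot)=\bot$.
\end{defn}

The argument rests on the following dichotomy.

\begin{lem}\label{dichotomy}
The following hold.
\begin{enumerate}[leftmargin=*]
\item If $y$ is a conical cell over $(M,b)$, then for all $(h,v)\colon(M',b')\to(M,b)$ and $\tau\colon M'\to[1]$ we have
\[c_\tau\bigl(y\cdot(h,v)\bigr)=y\cdot(c_\tau h,v).\]
\item The non-conical cells form a subpresheaf $Y'\subseteq Y$ of rank at most $k-1$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), write $y=(\alpha,g,u)$. The map $c_\tau h$ is a morphism of $\cA$, because $M$ has a least element and $\cA$ is full. We need to compare $c_\tau(gh)$ with $g\circ c_\tau h$. If $\tau(m)=1$, both send $m$ to $g(h(m))$. If $\tau(m)=0$, they send $m$ to $\bot$ and to $g(\bot)$ respectively, and these agree since $y$ is conical.

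For (2), a map $g\colon M\to P_\alpha$ takes values in $(P_\alpha)_{\ge g(\bot)}$. So it fails to preserve $\bot$ if and only if it factors through $(P_\alpha)_{\ge p}$ for some $p\neq\bot$. Hence $Y'$ is the image of
\[\coprod_\alpha\ \coprod_{p\in P_\alpha\setminus\{\bot\}}N\bigl((P_\alpha)_{\ge p}\bigr)\times\cB(-,b_\alpha)\to Y.\]
By (C3), each poset $(P_\alpha)_{\ge p}$ is isomorphic to an object of $\cA$. Its height is at most $k-1$, since any chain in it can be prolonged by $\bot$ in $P_\alpha$.
\end{proof}

The point of (1) is that the operator $(c_\tau h,v)$ does not depend on $y$. A relation between two conical cells therefore implies the corresponding relations between the cones of all their restrictions.

\section{Pairing of cells with their cones}\label{pairing}

We keep the presentation $\pi\colon Y\to X$ of rank at most $k$. The homotopy $c$ does not descend to $X$ in general, as one sees when $X$ is the interval with its endpoints identified. In this section we construct an intermediate quotient to which it does descend, and we use it to decompose every subpresheaf of $X$.

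\subsection{The unfolding of a presentation}

We set $X'=\pi(Y')\subseteq X$.

\begin{defn}
A \emph{top relation} is a pair $(y,\overline y)$ of cells of $Y$ over the same object such that $\pi(y)=\pi(\overline y)$ and this cell does not lie in $X'$. The \emph{unfolding} of $\pi$ is the quotient $q\colon Y\to Q$ by the equivalence relation generated by the pairs
\[\bigl(y\cdot(h,v),\ \overline y\cdot(h,v)\bigr),\]
where $(y,\overline y)$ is a top relation and $(h,v)$ is any operator that can be applied to it.
\end{defn}

The generating pairs are stable under restriction, so $Q$ is a presheaf. They are identified by $\pi$, so $\pi$ factors as
\[Y\xrightarrow{\ q\ }Q\xrightarrow{\ p\ }X.\]
We set $Q'=q(Y')\subseteq Q$.

\begin{prop}\label{unfolding}
The unfolding has the following features.
\begin{enumerate}[leftmargin=*,label={\normalfont(U\arabic*)}]
\item\label{Urank} The presheaves $X'$ and $Q'$ have rank at most $k-1$.
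\item\label{Ubij} Every cell of $X$ that does not lie in $X'$ has exactly one preimage under $p$.
\item\label{Ucone} The formula $c_\tau q(y)=q(c_\tau y)$ defines a homotopy $c\colon Q\times I\to Q$ with $c_1=\id$. The map $c_0$ is idempotent and has discrete image.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of \ref{Urank}]
Both are quotients of $Y'$, so this follows from Lemma~\ref{dichotomy}(2).
\end{proof}

\begin{proof}[Proof of \ref{Ubij}]
A preimage exists because $\pi$ is an epimorphism. If $q(y)$ and $q(\overline y)$ are two preimages, then $(y,\overline y)$ is a top relation, and so $q(y)=q(\overline y)$.
\end{proof}

\begin{proof}[Proof of \ref{Ucone}]
We need to check that $q\circ c_\tau$ identifies the two members of each generating pair. Let $(y,\overline y)$ be a top relation. Neither $y$ nor $\overline y$ lies in $Y'$, because their common image does not lie in $X'$. So both are conical, and we have
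\[
\begin{array}{rcll}
q\bigl(c_\tau(y\cdot(h,v))\bigr)&=&q\bigl(y\cdot(c_\tau h,v)\bigr)&\quad\text{Lemma~\ref{dichotomy}(1)}\\[2pt]
&=&q\bigl(\overline y\cdot(c_\tau h,v)\bigr)&\quad\text{generating pair}\\[2pt]
&=&q\bigl(c_\tau(\overline y\cdot(h,v))\bigr)&\quad\text{Lemma~\ref{dichotomy}(1).}
\end{array}
\]
Thus $c$ is well defined on $Q$. Naturality and the identities $c_1=\id$ and $c_0c_0=c_0$ are inherited from $Y$. The image of $c_0$ is a quotient of the discrete presheaf $c_0(Y)$, and so it is discrete by Lemma~\ref{discrete}.
\end{proof}

\subsection{Decomposition of subpresheaves}

We first express subpresheaves of $X$ in terms of subpresheaves of $X'$ and of $Q$.

\begin{prop}\label{firstpushout}
For every subpresheaf $B\subseteq X$, the square
\[
\begin{tikzcd}
p^{-1}(B\cap X')\ar[r,hook]\ar[d,"p"']&p^{-1}(B)\ar[d,"p"]\\
B\cap X'\ar[r,hook]&B
\end{tikzcd}
\]
is a pushout.
\end{prop}

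\begin{proof}
Pushouts are computed objectwise. The square is a pullback, and its horizontal maps are injective. By \ref{Ubij}, the map $p$ induces a bijection between the complements of their images.
\end{proof}

Next we turn to subpresheaves of $Q$. Such a subpresheaf need not be stable under $c$, but it becomes so after discarding a part of smaller rank.

\begin{defn}
The \emph{conical part} of a subpresheaf $C\subseteq Q$ is the subpresheaf $C^{\mathrm c}\subseteq C$ generated by those cells of $C$ that are of the form $q(y)$ with $y$ conical.
\end{defn}

\begin{prop}\label{secondpushout}
For every subpresheaf $C\subseteq Q$, the following hold.
\begin{enumerate}[leftmargin=*]
\item The square of inclusions
\[
\begin{tikzcd}
C^{\mathrm c}\cap Q'\ar[r,hook]\ar[d,hook]&C^{\mathrm c}\ar[d,hook]\\
C\cap Q'\ar[r,hook]&C
\end{tikzcd}
\]
is a pushout.
\item The presheaf $C^{\mathrm c}$ is homotopy equivalent to a discrete presheaf.
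\end{enumerate}
\end{prop}

\begin{proof}
For (1), let $q(y)$ be a cell of $C$. It lies in $C^{\mathrm c}$ if $y$ is conical, and in $Q'$ otherwise. So $C$ is the union of $C^{\mathrm c}$ and $C\cap Q'$, whose intersection is $C^{\mathrm c}\cap Q'$.

For (2), a cell of $C^{\mathrm c}$ has the form $z=q(y)\cdot(h,v)$, where $y$ is conical and $q(y)$ lies in $C$. By Lemma~\ref{dichotomy}(1) we have
\[c_\tau z=q(y)\cdot(c_\tau h,v),\]
which is again a cell of $C^{\mathrm c}$. So the homotopy from \ref{Ucone} restricts to $C^{\mathrm c}$. It connects the idempotent $c_0$ to the identity, and hence the inclusion $c_0(C^{\mathrm c})\subseteq C^{\mathrm c}$ is a homotopy equivalence with inverse $c_0$. Finally, $c_0(C^{\mathrm c})$ is a subpresheaf of $c_0(Q)$, and so it is discrete by \ref{Ucone} and Lemma~\ref{discrete}.
\end{proof}

\section{Proof of the theorem}

We return to an arbitrary Grothendieck topos $\cE$. The two pushouts from Section~\ref{pairing} combine into an induction principle, from which the main theorem follows.

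\begin{thm}\label{generation}
Let $\cG$ be a class of objects of $\Psh(\cA;\cE)$ with the following properties.
\begin{enumerate}[leftmargin=*,label={\normalfont(G\arabic*)}]
\item\label{Gdisc} It contains the discrete objects.
\item\label{Ghtpy} It contains every object that is homotopy equivalent to one of its members.
\item\label{Gpo} It contains the pushout of every span of its members in which one of the two maps is a monomorphism.
\item\label{Gseq} It contains the colimit of every sequence of monomorphisms between its members.
\end{enumerate}
Then $\cG$ contains all objects.
\end{thm}

\begin{proof}
Assume first that $\cE=\Psh(\cB)$. We show by induction on $k\ge-1$ that every $k$-bounded presheaf belongs to $\cG$. For $k=-1$ this holds because the empty presheaf is discrete.

Let $k\ge0$, and let $B$ be a subpresheaf of a presheaf $X$ with a presentation of rank at most $k$. Let $p\colon Q\to X$ be its unfolding.
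\begin{itemize}[leftmargin=*]
\item We claim that every subpresheaf $C\subseteq Q$ belongs to $\cG$. By \ref{Urank}, the presheaves $C\cap Q'$ and $C^{\mathrm c}\cap Q'$ are $(k-1)$-bounded, so they belong to $\cG$ by induction. The presheaf $C^{\mathrm c}$ belongs to $\cG$ by Proposition~\ref{secondpushout}(2), \ref{Gdisc} and \ref{Ghtpy}. The claim follows from Proposition~\ref{secondpushout}(1) and \ref{Gpo}.
\item By the claim, $p^{-1}(B)$ and $p^{-1}(B\cap X')$ belong to $\cG$. By \ref{Urank}, the presheaf $B\cap X'$ is $(k-1)$-bounded, so it belongs to $\cG$ by induction. Hence $B$ belongs to $\cG$ by Proposition~\ref{firstpushout} and \ref{Gpo}.
\end{itemize}
This completes the induction. An arbitrary presheaf then belongs to $\cG$ by Remark~\ref{exhaustion} and \ref{Gseq}.

For a general $\cE$, consider the functor $\mathbf a\colon\Psh(\cA;\Psh(\cB))\to\Psh(\cA;\cE)$. It preserves discrete objects, products with $I$, monomorphisms and colimits. So the preimage of $\cG$ satisfies the four conditions, and contains all objects by the first part. Since $\mathbf a$ is essentially surjective, $\cG$ contains all objects as well.
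\end{proof}

\begin{thm}\label{maintheorem}
Let $\cA$ be a conical site and $\cE$ a Grothendieck topos. For every $X$ in $\Psh(\cA;\cE)$, the counit $LTX\to X$ is a weak equivalence. The functor
\[T\colon\Psh(\cA;\cE)\to\Psh(\Delta;\cE)\]
preserves and reflects weak equivalences, and is both a left and a right Quillen equivalence.
\end{thm}

\begin{proof}
By Proposition~\ref{quillenpairs} and Remark~\ref{gluing}, the functors $T$ and $L$ preserve colimits, monomorphisms and weak equivalences. Let $\cG$ be the class of objects $X$ for which $LTX\to X$ is a weak equivalence. We verify the hypotheses of Theorem~\ref{generation}.
\begin{itemize}[leftmargin=*]
\item For a discrete object $E$ we have $LTE\cong E\times N[0]\cong E$, and the counit is invertible. This gives \ref{Gdisc}.
\item A homotopy equivalence $f$ is a weak equivalence, and hence so is $LTf$. Two-out-of-three gives \ref{Ghtpy}.
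\item Since $LT$ preserves colimits and monomorphisms, Remark~\ref{gluing} gives \ref{Gpo} and \ref{Gseq}.
\end{itemize}
So the counit is always a weak equivalence. If $Tf$ is a weak equivalence, then so is $LTf$, and therefore so is $f$. As the unit $K\to TLK$ is invertible, $L$ and $T$ induce inverse equivalences of homotopy categories. Both are left Quillen, so the Quillen pairs in which $T$ is the right adjoint and the left adjoint are both Quillen equivalences.
\end{proof}

We now draw three consequences.

\subsection{Dedekind cubical sets}

Recall that the \emph{test model structure} on $\Psh(\square)$ has the monomorphisms as cofibrations, and that its weak equivalences are the maps that induce weak homotopy equivalences between the nerves of the categories of elements $\square/X$; see \cite{Cisinski,BM}.

\begin{cor}\label{dedekind}
For the type-theoretic model structure on Dedekind cubical sets, the following hold.
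\begin{enumerate}[leftmargin=*]
\item Triangulation is a left and a right Quillen equivalence to the Kan--Quillen model structure.
\item The model structure coincides with the test model structure.
\item A fibration is acyclic if and only if it has the right lifting property against $L\partial\Delta[k]\to N[k]$ for all $k\ge0$.
\end{enumerate}
\end{cor}

\begin{proof}
Statement (1) is Theorem~\ref{maintheorem} for $\cA=\cD$ and $\cE=\set$.

For (2), consider the natural functors $\Delta/TX\to\cD/X\leftarrow\square/X$. Their comma categories over an object $NP\to X$ are $\Delta/TNP$ and $\square/NP$. The first is weakly contractible because $P$ has a least element. The second is weakly contractible because it is a retract of a category with a terminal object, $P$ being a retract of a cube. By Quillen's Theorem~A, both functors are weak homotopy equivalences. Since the nerve of $\Delta/TX$ is naturally weakly equivalent to $TX$, the test weak equivalences are the maps that $T$ sends to weak equivalences. We conclude by Theorem~\ref{maintheorem}.

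For (3), let $f$ be a fibration, so that $Tf$ is a Kan fibration. By adjunction, the lifting property says that $Tf$ is acyclic, which by Theorem~\ref{maintheorem} holds if and only if $f$ is.
\end{proof}

\subsection{De Morgan cubical type theory}

We equip $V$ with the operations of Kleene's strong three-valued logic \cite[\S64]{Kleene}. That is, $\wedge$ and $\vee$ are the minimum and the maximum for the auxiliary total order in which $\uu$ lies between $\ff$ and $\vv$, and $\neg$ exchanges $\ff$ and $\vv$ and fixes $\uu$. Let $J=NV$, with endpoints $0=\ff$ and $1=\vv$, and let $\Omega$ be the subobject classifier of $\Psh(\square_V)\simeq\Psh(\cK)$.

\begin{prop}\label{kleene}
The presheaf $J$ has the following features.
\begin{enumerate}[leftmargin=*,label={\normalfont(J\arabic*)}]
\item\label{Jalg} It is a De Morgan algebra with disjoint endpoints, and it is representable on the category $\square_V$, which has finite products.
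\item\label{Jface} The map $J\to\Omega$ given by $r\mapsto[r=1]$ is a homomorphism of bounded lattices, and $[\neg r=1]=[r=0]$.
\item\label{Jall} Universal quantification over $J$ preserves finite joins, and the propositions $\forall i.[i=0]$ and $\forall i.[i=1]$ are false.
\item\label{Jmodel} The $J$-model structure on ternary cubical sets coincides with the $I$-model structure.
\end{enumerate}
\end{prop}

\begin{proof}
For \ref{Jalg}, a bounded chain with an order-reversing involution is a De Morgan algebra, so we only need the operations to be monotone for the order of $V$. The map $\neg$ is an automorphism of $V$. The map $-\wedge w$ is constant for $w=\ff$, and fixes the least element $\uu$ otherwise; in both cases it is monotone. The statement for $\vee$ follows by the De Morgan law.

For \ref{Jface}, let $r\colon P\to V$. A map $h\colon M\to P$ belongs to the sieve $[r=1]$ if and only if $rh$ is constant at $\vv$. Since $\vv$ is maximal in $V$, this happens if and only if $r(h(\bot))=\vv$. It remains to observe that, for $w,w'\in V$, we have $w\wedge w'=\vv$ exactly when both are $\vv$, that $w\vee w'=\vv$ exactly when one of them is $\vv$, and that $\neg w=\vv$ exactly when $w=\ff$.

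For \ref{Jall}, the quantifier sends a sieve $S$ on $P\times V$ to the sieve of all $h\colon M\to P$ with $h\times\id_V\in S$. This operation preserves unions. The last assertion holds because the projection $M\times V\to V$ is never constant.

For \ref{Jmodel}, both model structures have the same cofibrations. By Remark~\ref{contractible}, the projections $X\times J\to X$ and $X\times I\to X$ are homotopy equivalences with respect to $I$. The map $N\kappa\colon J\to I$ from Example~\ref{externary} preserves the endpoints, so every $I$-homotopy yields a $J$-homotopy, and the projections are homotopy equivalences with respect to $J$ as well. By Lemma~\ref{criterion}, the identity is left Quillen in both directions.
\end{proof}

We quote the construction of the model of type theory from the literature. Consider a small category with finite products, and a representable presheaf on it that is a bounded distributive lattice with disjoint endpoints. Declare all propositions to be cofibrant. These data satisfy the axioms of Orton--Pitts \cite{OP}, and the interval is tiny, as required in \cite{LOPS}. By these two papers, the construction of \cite{CCHM} then yields a model of type theory with dependent sums and products, path types, composition, gluing and univalent universes, in which a type is a family equipped with a composition structure. Classically, a family admits such a structure if and only if it is a naive fibration; see \cite{GS}.

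\begin{cor}\label{demorgan}
For ternary cubical sets and the interval $J$, this construction yields a model of the De Morgan cubical type theory of \cite{CCHM}. The presheaves underlying its closed types are the fibrant objects of a model structure, and the families underlying the types over them are its fibrations between fibrant objects. Triangulation is a left and a right Quillen equivalence from this model structure to the Kan--Quillen model structure.
\end{cor}

\begin{proof}
The construction applies by \ref{Jalg}. The remaining syntax of \cite{CCHM} consists of the De Morgan algebra of interval expressions, the face lattice with its map from the interval, and the quantifier on face formulas. These are interpreted in $J$ and $\Omega$, and their defining equations hold by \ref{Jalg}, \ref{Jface} and \ref{Jall}. The description of the types follows from Theorem~\ref{cisinski}(2) for the $J$-model structure. The last assertion follows from \ref{Jmodel} and from Theorem~\ref{maintheorem} for $\cA=\cK$.
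\end{proof}

\begin{rmk}
This is consistent with the counterexample recalled in the introduction. In De Morgan cubical sets the reversal fixes no vertex. In ternary cubical sets it fixes $\uu$, and the cone to $\uu$ descends to the quotient of $J$ by the reversal.
\end{rmk}

\subsection{Diagrams of cubical sets}

Allowing coefficients in a topos gives cubical models for diagrams of spaces and for higher categories.

\begin{cor}
Let $\cB$ be an elegant Reedy category in the sense of \cite{BR}. Then $\Psh(\cA\times\cB)$ is Quillen equivalent, via triangulation, to the injective model structure on simplicial presheaves on $\cB$. In particular, a left Bousfield localization of $\Psh(\cA\times\Theta_n)$ is Quillen equivalent to Rezk's model \cite{Rezk} for $(\infty,n)$-categories.
\end{cor}

\begin{proof}
By Theorem~\ref{maintheorem}, it suffices to identify the $I$-model structure on $\Psh(\Delta\times\cB)$ with the injective one. They have the same cofibrations, and the identity is left Quillen from the former to the latter by Lemma~\ref{criterion}.

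Conversely, the injective model structure is the Reedy one \cite{BR}. So its acyclic cofibrations are generated by pushout-products of monomorphisms of $\Psh(\cB)$ with horn inclusions. These are acyclic cofibrations in the $I$-model structure, by Lemma~\ref{Lhorn} for $\cA=\Delta$ and two-out-of-three.

Finally, $\Theta_n$ is elegant \cite{BR}, and Rezk's model is the localization of the injective model structure at a set $S$ of maps. The functor $L$ induces a Quillen equivalence from it to the localization at $LS$ \cite[Theorem~3.3.20]{Hirschhorn}.
\end{proof}

\subsubsection*{The statements for one connection}

Consider the category of cubes and chains with the maps that preserve binary meets. Its restriction to the cubes is the cartesian cube category with the single connection $\wedge$, and the retractions from Example~\ref{exdedekind} belong to it. It is not a full subcategory of posets. However, the proofs of Theorems~\ref{generation} and~\ref{maintheorem} use fullness only for maps between chains, constant maps, inclusions of principal up-sets and factorizations through them, and the maps $c_\tau g$. All of these preserve meets, the last ones provided that $g$ and $\tau$ do. So both theorems hold for this site with the same proofs, where $NP$ now consists of the meet-preserving maps. For $\cE=\set$ this recovers the theorem of Cavallo--Sattler \cite{CSElegance}.

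\begin{thebibliography}{ACCRS24}

\bibitem[ACCRS24]{ACCRS}
S.~Awodey, E.~Cavallo, T.~Coquand, E.~Riehl, and C.~Sattler, \emph{The equivariant model structure on cartesian cubical sets}, arXiv:2406.18497 (2024).

\bibitem[BM17]{BM}
U.~Buchholtz and E.~Morehouse, \emph{Varieties of cubical sets}, Relational and Algebraic Methods in Computer Science, Lecture Notes in Comput. Sci., vol.~10226, Springer, 2017.

\bibitem[BR13]{BR}
J.~E. Bergner and C.~Rezk, \emph{Reedy categories and the $\Theta$-construction}, Math. Z. \textbf{274} (2013), 499--514.

\bibitem[CCHM18]{CCHM}
C.~Cohen, T.~Coquand, S.~Huber, and A.~M\"ortberg, \emph{Cubical type theory: a constructive interpretation of the univalence axiom}, TYPES 2015, LIPIcs, vol.~69, 2018.

\bibitem[Cis02]{CisinskiTopos}
D.-C. Cisinski, \emph{Th\'eories homotopiques dans les topos}, J. Pure Appl. Algebra \textbf{174} (2002), 43--82.

\bibitem[Cis06]{Cisinski}
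D.-C. Cisinski, \emph{Les pr\'efaisceaux comme mod\`eles des types d'homotopie}, Ast\'erisque \textbf{308} (2006).

\bibitem[CS22]{CSElegance}
E.~Cavallo and C.~Sattler, \emph{Relative elegance and cartesian cubes with one connection}, arXiv:2211.14801 (2022).

\bibitem[CS26]{CSReversals}
E.~Cavallo and C.~Sattler, \emph{Eliminating reversals from cubical type theories}, preprint (2026).

\bibitem[GOR23]{GOR}
A.~Gagna, V.~Ozornova, and M.~Rovelli, \emph{Nerves and cones of free loop-free $\omega$-categories}, Tunis. J. Math. \textbf{5} (2023).

\bibitem[GS17]{GS}
N.~Gambino and C.~Sattler, \emph{The Frobenius condition, right properness, and uniform fibrations}, J. Pure Appl. Algebra \textbf{221} (2017), 3027--3068.

\bibitem[Hir03]{Hirschhorn}
P.~S. Hirschhorn, \emph{Model categories and their localizations}, Math. Surveys Monogr., vol.~99, Amer. Math. Soc., 2003.

\bibitem[HR22]{HR}
P.~Hackney and M.~Rovelli, \emph{Induced model structures for higher categories}, Proc. Amer. Math. Soc. \textbf{150} (2022).

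\bibitem[JT07]{JT}
A.~Joyal and M.~Tierney, \emph{Quasi-categories vs Segal spaces}, Contemp. Math., vol.~431, Amer. Math. Soc., 2007, 277--326.

\bibitem[Kle52]{Kleene}
S.~C. Kleene, \emph{Introduction to metamathematics}, North-Holland, 1952.

\bibitem[KV20]{KV}
K.~Kapulkin and V.~Voevodsky, \emph{A cubical approach to straightening}, J. Topol. \textbf{13} (2020), 1682--1700.

\bibitem[LOPS18]{LOPS}
D.~R. Licata, I.~Orton, A.~M. Pitts, and B.~Spitters, \emph{Internal universes in models of homotopy type theory}, FSCD 2018, LIPIcs, vol.~108, 2018.

\bibitem[OP18]{OP}
I.~Orton and A.~M. Pitts, \emph{Axioms for modelling cubical type theory in a topos}, Log. Methods Comput. Sci. \textbf{14} (2018), no.~4.

\bibitem[Rez10]{Rezk}
C.~Rezk, \emph{A cartesian presentation of weak $n$-categories}, Geom. Topol. \textbf{14} (2010), 521--571.

\bibitem[Sat17]{SattlerEEP}
C.~Sattler, \emph{The equivalence extension property and model structures}, arXiv:1704.06911 (2017).

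\bibitem[Sat18a]{SattlerTalk}
C.~Sattler, \emph{Do cubical models of type theory also model homotopy types?}, lecture at the Hausdorff Research Institute for Mathematics, Bonn, 2018.

\bibitem[Sat18b]{SattlerIdempotent}
C.~Sattler, \emph{Idempotent completion of cubes in posets}, arXiv:1805.04126 (2018).

\bibitem[Ste12]{Steiner}
R.~Steiner, \emph{The algebraic structure of the universal complicial sets}, J. Pure Appl. Algebra \textbf{216} (2012).

\bibitem[SW21]{SW}
T.~Streicher and J.~Weinberger, \emph{Simplicial sets inside cubical sets}, Theory Appl. Categ. \textbf{37} (2021), 276--286.

\end{thebibliography}

\end{document}
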